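\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,theorem,fullpage}
\theorembodyfont{\slshape}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{prf}[1][\!\!]{\noindent\emph{Proof #1 -- }}{\hfill$\square$\medskip}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Hh{\mathcal H}
\newcommand\Xx{\mathcal X}
\newcommand\SL{\mathrm{SL}_2}
\newcommand\GL{\mathrm{GL}_2}
\newcommand\im{\operatorname{Im}}
\newcommand\gen[1]{\langle #1\rangle}
\newcommand\smat[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}

\title{Effective Siegel's Theorem for Modular Curves\\ over Fields of Growing Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the height of points, integral or not, whose degree is as large as a power of the level, on the modular curves attached to matrix rings. Apart from cusps and CM points, the only exceptions have a symmetry of Atkin--Lehner type. In particular, every point of $X_1(n)$ of degree below $cn^{1/4}$ is a cusp, so that the torsion of elliptic curves over number fields is bounded polynomially in the degree.
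\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
Let $X$ be a modular curve over a number field $K$, let $j$ be the modular invariant, and let $R$ be a finitely generated subring of $K$. The integral points of $X$ form the set
$$X(R,j)=\{P\in X(K): j(P)\in R\}.$$
Siegel's theorem says that this set is finite when $X$ is \textsl{Siegelian}, that is, has positive genus or at least three cusps. Baker's method makes this effective for most modular curves.

\begin{theo}[Bilu and Illengo \cite{BI11}]
The set $X(R,j)$ can be effectively determined if the level of $X$ does not divide $2^{20}\cdot3^7\cdot5^3\cdot7^2\cdot11\cdot13$, or if $X$ is Siegelian and its level is a prime power other than $25$.
\end{theo}

The explicit height bounds obtained by this method \cite{Sh14,Ca19} grow exponentially with the level and with the degree of $K$. Recently, effective forms of Vojta's inequality for points of bounded degree were announced by Alp\"oge with a collaborator and by OpenAI \cite{OAI26}. They would settle effectivity for every individual curve; the explicit version quoted in \cite{As26} involves the degree of the curve to the power $4\cdot10^{16}$. Here we consider a question in which neither the curve nor the degree is fixed:
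\begin{quote}
\textsl{can one determine $X(R,j)$, for all $K$ and $R$ at once, when $[K:\Q]$ grows like a power of the level?}
\end{quote}

Let $A$ be a subring of finite index $I$ in $M=\mathrm M_2(\Z)$, and let $n$ be the least positive integer with $nM\subset A$. We denote by $X_A$ the modular curve over $\Q$ attached to the group $(A/nM)^\times$. Examples are $X_0(n)$, with $I=n$, and the curves of the split and non-split Cartan subgroups, with $I=n^2$. The curve of an arbitrary subgroup of $\GL(\Z/m\Z)$ maps to $X_A$, where $A$ is the ring spanned by this subgroup.

A point is \textsl{trivial} if it is a cusp or a CM point; the trivial points of given degree can be listed effectively. A non-trivial point of $X_A(K)$ is represented by an elliptic curve $E/K$ and a basis of $E[n]$ in which the Galois group of $K$ acts through $A/nM$. We call the point \textsl{reflexive} if there are $\sigma\in\mathrm{Gal}(\bar\Q/\Q)$ and an isogeny $\psi\colon E^\sigma\to E$ such that
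\begin{equation}\label{E.refl}
\deg\psi<n^2I^{-1/2},\qquad \mathrm{Tr}\bigl(\psi\sigma a\mid E[n]\bigr)=0\quad\text{for all }a\in A.
\end{equation}
For a point $(E,C)$ of $X_0(n)$ this requires an isogeny $(E/C)^\sigma\to E$ of degree below $\sqrt n$. The basic example is a point conjugate to its image under the Fricke involution.

Our main result follows. All constants in this article are absolute and effective, and $h$ is the absolute logarithmic height.

\begin{theo}\label{T.main}
There is a constant $c>0$ with the following property. Let $K$ be a number field of degree $d\leqslant cI^{1/4}$, and let $E$ represent a point of $X_A(K)$ which is neither trivial nor reflexive. Then
$$h(j(E))\ll\iota^2\log I,$$
where $\iota\leqslant d$ is the number of embeddings $\sigma\colon K\to\bar\Q$ such that $E^\sigma$ is isogenous to $E$.
\end{theo}

The bound involves neither the discriminant of $K$ nor the ring $R$. It is small enough to conflict with the known lower bounds for the height, which gives a complete determination of the points.

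\begin{theo}\label{T.points}
There are constants $c,\delta>0$ such that the following holds.
\begin{enumerate}\addtolength{\itemsep}{-0.4\baselineskip}
\item Every point of $X_A$ of degree at most $cI^\delta$ is trivial or reflexive.
\item Every point of $X_1(n)$ of degree at most $cn^{1/4}$ is a cusp.
\item If $X_0(n)$ has a non-trivial and non-reflexive point of degree $d$, then $n\ll d^4+d^2\iota^4(\log2d)^2$. For $n>1$, non-reflexivity is automatic if $\iota=1$, and also if $n$ is prime and $d$ is odd.
\end{enumerate}
\end{theo}

Both theorems are unconditional, and do not use the announcements mentioned above. By the second item, a torsion point of an elliptic curve over a field of degree $d$ has order $O(d^4)$. This proves the conjecture that torsion is polynomially bounded, see \cite{CP18}. The bounds of Merel \cite{Me96} and Parent \cite{Pa99} are at least exponential in $d$; see also the recent proof in \cite{Ya26}.

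The closest earlier work is that of Parent \cite{Pa18}. Assuming a conjecture of Brumer, he combined Merel's winding quotient with Mumford's inequality \cite{Mu65} to bound by $O(p^5\log p)$ the height of the quadratic points of $X_0(p)$ not coming from $X_0^+(p)(\Q)$. We use the same two tools, in the spirit of the method of Demjanenko and Manin \cite{Ma69}. The additional ingredient is a relation between Hecke correspondences whose coefficients are all positive. It plays the role that the volume estimates of Hwang and To play over function fields in the work of Bakker and Tsimerman \cite{BT16}.

Our results fall short of what one expects in two ways. The exponent $1/4$ is unlikely to be optimal. More seriously, we cannot remove the reflexive points, which include those lying over points of half the degree on $X_0^+(n)$ or on the curves of Cartan normalizers. For them we only obtain a reduction to Vojta's inequality on one fixed curve (Proposition~\ref{P.refl}).

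\subsection{Notation and Conventions}
We write $\bar x$ for the adjugate of a matrix $x$. The lattice $M$ is self-dual for the form $\mathrm{Tr}(x\bar x')$. For a lattice $L\subset \mathrm M_2(\Q)$ we denote by $L^*$ its dual, and by $L^+$ the set of its elements of positive determinant.

The integer $N$ is always divisible by $12$, and $\Gamma=\Gamma(N)$. Let $\Xx$ be the complete curve over $\Q$ classifying elliptic curves $E$ with an isomorphism $\alpha\colon(\Z/N\Z)^2\to E[N]$, and let $X=\Gamma\backslash\bar\Hh$ be one of its geometric components. Bases are chosen so that the isogenies $E_w\to E_z$, for $w,z\in\Hh$, are the matrices $x\in M^+$ with $xw=z$. A \textsl{fibre} means a fibre of $j$ on $X$, and $\mu$ is its degree. We denote by $\pi$ the map from $X$ to the corresponding curve $X^0$ of level $12$; the latter has genus $25$ and degree $576$ over the $j$-line.

We put $h(P)=h(j(P))$. Let $J$ be the Jacobian of $X$, and let $[P]\in J(\bar\Q)\otimes\R$ be the class of $P$ minus a cusp. By the Manin--Drinfeld theorem it does not depend on the cusp. Hence $P\mapsto[P]$ commutes with Hecke correspondences and vanishes on fibres. We write $\gen{P,Q}$ for the N\'eron--Tate pairing of $[P]$ and $[Q]$. Functions of points are extended linearly to divisors.

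Sums over places $v$ are taken in a sufficiently large number field, with the usual weights $n_v$. We put $\kappa_v=\log N$ for infinite $v$ and $\kappa_v=-\log|N|_v$ for finite $v$, so that $\sum n_v\kappa_v=2\log N$.

\subsection{Plan of the Article}
Section~\ref{S.mumford} gives Mumford's inequality on $X$ with a sharp error term. Section~\ref{S.rel} contains the two relations between Hecke translates, and Section~\ref{S.isog} an estimate needed for isogenous conjugates. The theorems are proved in Section~\ref{S.proof}, and the reflexive points are discussed in Section~\ref{S.refl}.

\section{Mumford's Inequality}\label{S.mumford}
\subsection{Green Functions}
Fix a non-cuspidal $P\in X(\bar\Q)$ and put $H=h(P)+\log N$. Let $\lambda_v$ be a N\'eron function \cite[Chapter 11]{La83} of the degree zero divisor $P-\mu^{-1}j^*(\infty)$, and put $g_v=\lambda_v+\mu^{-1}\log^+|j|_v$. The only singularity of $g_v$ is at $P$. Since N\'eron functions are compatible with push-forward, we may fix the additive constant by
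\begin{equation}\label{E.norm}
\sum_{j(Q)=a}g_v(Q)=\log^+|a|_v+\log^+|j(P)|_v-\log|a-j(P)|_v .
\end{equation}
Then $g=\sum n_vg_v$ satisfies, for non-cuspidal $Q\ne P$,
\begin{equation}\label{E.neron}
g(Q)=-\gen{P,Q}+\frac{h(P)+h(Q)}\mu.
\end{equation}
Indeed, the two sides differ by a constant by N\'eron's formula, and summing over a fibre shows that the constant is $0$.

\begin{prop}\label{P.lower}
For every place $v$ we have $g_v\geqslant-O(\kappa_v/\mu)$.
\end{prop}
\begin{prf}
If $v$ is finite and $v\nmid N$, then $g_v$ is the intersection multiplicity with $P$ on the smooth model, hence non-negative.

Let $v$ be infinite. Then $g_v(Q)$ is the symmetric Green function at $(P,Q)$ of the probability measure $\omega$ obtained by lifting the uniform measure on $|j|=1$. Applying the minimum principle in each variable, we may assume that $P$ and $Q$ lie over this circle. Let $k_t$ be the heat kernel of $\Gamma\backslash\Hh$ and $V=\pi\mu/3$ the volume. The hyperbolic Green function is
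$$G(P,Q)=2\pi\int_0^\infty\bigl(k_t(P,Q)-V^{-1}\bigr)\,dt .$$
Its sum over a fibre is the Green function of level $1$. Hence its $\omega$-averages are $O(1/\mu)$, and $g_v(Q)=G(P,Q)+O(1/\mu)$. The values $k_1(P,P)$ and $k_1(Q,Q)$ are bounded by their level $1$ analogues. Selberg's eigenvalue bound $3/16$ \cite{Se65} therefore gives $k_t(P,Q)-V^{-1}\ll e^{-3t/16}$ for $t\geqslant1$. We use this for $t\geqslant6\log\mu$, and $k_t\geqslant0$ for smaller $t$.

Finally, let $v\mid p$, where $N=N'p^k$ with $k\geqslant1$ and $p\nmid N'$. Over $W(\bar{\mathbb F}_p)[\zeta_{p^k}]$ the curve $X$ has a regular model with reduced special fibre \cite[Chapters 5, 10, 13]{KM85}. This fibre has $m=p^{k-1}(p+1)$ components, which we call \textsl{principal}. On each of them $j$ has degree $\mu/m$, and each passes through all the $s=(p-1)|\SL(\Z/N'\Z)|/24$ supersingular points.

Make a base extension, of degree $f$ say, over which $P$ and $Q$ are rational, and desingularize. In the unit $\log p/(f\varphi(p^k))$, the value $g_v(Q)$ is the intersection number of $Q$ with a divisor $D=P+\sum a_Cm_CC$. Here $C$ runs over the components of the special fibre, $m_C$ is the multiplicity, and $D\cdot C$ equals $1/m$ for principal $C$ and $0$ otherwise. By \eqref{E.norm}, applied to an $a$ with general reduction, the $a_C$ with $C$ principal have sum $0$. For the other $C$ we have
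$$\sum_{C'\ne C}(a_{C'}-a_C)m_{C'}(C'\cdot C)=-P\cdot C\leqslant0 .$$
By connectedness, the minimum $a_0$ of the $a_C$ is attained at a principal component $C_0$. Subtract $a_0$ times the special fibre from $D$, push the resulting effective divisor to the original model, and intersect with $C_0$. We obtain
$$f/m\geqslant s\sum_{C\text{ principal}}(a_C-a_0)=-sma_0 .$$
Thus $g_v\geqslant-\log p/(sm^2\varphi(p^k))$, and $sm^2\varphi(p^k)=(p^2-1)\mu/(12p)\geqslant\mu/8$.
\end{prf}

\subsection{Discs}
For each $v$ we choose an open disc $D_v\subset X$ containing $P$. There are three cases.

\smallskip
(a) \emph{The place $v$ is infinite.} After a change of basis $P=\Gamma z$, with $z$ in the standard fundamental domain. The disc is $\{\im z'>1/2\}/N\Z$, completed by the cusp.

(b) \emph{The place $v$ is finite and $|j(P)|_v>1$.} The disc is $|t|_v<1$, where $t=q^{1/N}$ is the Tate parameter at the cusp to which $P$ reduces.

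(c) \emph{The place $v$ is finite and $|j(P)|_v\leqslant1$.} Let $T$ be a parameter for the universal deformation of the reduction of $E_P$, vanishing at $E_P$. The disc is $|t|_v<1$, where $T=N^2t$. For $v\nmid N$ this is the residue disc. For $v\mid N$, the formal logarithm shows that a point killed by $N$ modulo $N^2$ is congruent modulo $N$ to a unique $N$-torsion point. So the level structure of $P$ extends over the disc, and embeds it in $X$.

\smallskip
Let $\gamma_v\geqslant0$ be the Green function of $D_v$ with pole at $P$, extended by $0$ outside $D_v$. In cases (b) and (c) it is $-\log|t-t(P)|_v$. In case (a) it is $\sum_{b\in N\Z}k(z'+b)$, where
$$k(z')=\log\frac{|z'-\bar z-i|}{|z'-z|}\leqslant\log\Bigl(1+\frac{2u}{|z'-z|}\Bigr),\qquad u=\min\{\im z,\im z'\}-\tfrac12 .$$
On a horizontal line $k$ decreases with the distance from $z$, and has integral $2\pi u$. Consider a horizontal progression of step $s$, and omit its nearest term on each side of $z$. Comparing the remaining sum with the integral, we find
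\begin{equation}\label{E.prog}
\pi u/s-O(1)\leqslant{\sum}'k\leqslant2\pi u/s .
\end{equation}

\begin{prop}\label{P.disc}
The function $\varepsilon_v=g_v-\gamma_v$ satisfies $\varepsilon_v\geqslant-O(\kappa_v/\mu)$, and the sum of $|\varepsilon_v|$ over any fibre is $O(\kappa_v)$.
\end{prop}
\begin{prf}
Outside $D_v$ the lower bound is Proposition~\ref{P.lower}. On $D_v$ the function $\varepsilon_v$ is constant in cases (b) and (c). In case (a) it becomes harmonic after subtracting $\mu^{-1}(\log^+|j|-2\pi\im z')$, which is $O(1/\mu)$. So the lower bound propagates from the boundary.

It remains to bound the sum of $\varepsilon_v$ over a fibre from above. The map $\pi$ sends $D_v$ onto a disc $D_v^0$, by $t\mapsto t^{N/12}$ in cases (a) and (b), and isomorphically in case (c). Hence the push-forward of $\varepsilon_v$ is $g_v^0-\gamma_v^0$, where $g_v^0$ is the analogue of $g_v$ on $X^0$ and $\gamma_v^0$ is the Green function of $D_v^0$.

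Now $g_v^0$ is a Weil function for the diagonal of the fixed surface $X^0\times X^0$. For infinite $v$ it is $-\log\mathrm{dist}(\pi P,\cdot)+O(1)$. For finite $v$ it is the depth of congruence with $\pi P$ on the integral model of $X^0$, up to $O(1)$ if $v\mid6$ and exactly otherwise. In each case the definition of the disc gives $g_v^0\leqslant\gamma_v^0+O(\kappa_v)$. We conclude by summing over the $576$ points of a fibre of $X^0$.
\end{prf}

Put $\gamma=\sum n_v\gamma_v$ and $\tilde g=\gamma+\sum n_v|\varepsilon_v|$. Then
\begin{equation}\label{E.tilde}
\max\{0,\gamma,g\}\leqslant\tilde g\leqslant g+O(\mu^{-1}\log N).
\end{equation}

\begin{prop}\label{P.height}
We have $h(P)/13-O(\log N)\leqslant\gen{P,P}\ll H$.
\end{prop}
\begin{prf}
On $X^0$, comparison of heights gives $\gen{\pi P,\pi P}=\frac{50}{576}h(P)+O(1+h(P)^{1/2})$. Write $\pi^*\pi P=P+D$. By the projection formula and \eqref{E.neron},
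$$\gen{P,P}=\gen{\pi P,\pi P}-2h(P)\deg D/\mu+g(D).$$
As $\deg D<\mu/576$, Proposition~\ref{P.lower} gives the lower bound. In all three cases $\gamma_v(D)\ll\log^+|j(P)|_v+\kappa_v$, and Proposition~\ref{P.disc} gives the upper bound.
\end{prf}

\section{The Two Relations}\label{S.rel}
\subsection{The Positive Relation}
Let $L$ be a lattice with $NM\subset L\subset M$, of index $I$ in $M$. Both $L$ and $L^*$ are stable under left and right multiplication by $\Gamma$. Let $Q=\Gamma w$ be a non-cuspidal algebraic point, and write $xQ$ for $\Gamma xw$. For $t,Y>0$ we define divisors with real coefficients and infinite support:
$$Z_L(t)=\sum_{x\in\Gamma\backslash L^+}e^{-2\pi t\det x}\,xQ,\qquad Z=Z_L(1/Y)+\frac{Y^2}IZ_{L^*}(Y).$$
Grouped by determinant, their classes converge in the finite-dimensional space $(\mathrm{End}(J)\otimes\R)[Q]$.

\begin{prop}\label{P.theta}
We have $[Z]=0$ and $\deg Z\leqslant(1+Y^2/I)\mu/12$.
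\end{prop}
The proof uses the classical theta kernel of signature $(2,2)$ and Kudla's Green function \cite{Ku97}.

\smallskip
\begin{prf}
For $z\in\Hh$ and $x=\smat abcd$ put
$$\xi=\frac{(c\bar w+d)z-(a\bar w+b)}{2\sqrt{\im z\im w}},\qquad \eta=\frac{(cw+d)z-(aw+b)}{2\sqrt{\im z\im w}},\qquad G_t=e^{-2\pi t(|\xi|^2+|\eta|^2)}.$$
Then $\det x=|\xi|^2-|\eta|^2$. Each of the functions $\phi_t=t\xi^2G_t$ and $\phi_t=(4\pi t|\xi|^2-1)G_t$ has Fourier transform $-t^{-2}\phi_{1/t}$. Poisson summation gives
\begin{equation}\label{E.poisson}
\sum_{x\in L}\phi_{1/Y}(x)+\frac{Y^2}I\sum_{x\in L^*}\phi_Y(x)=0 .
\end{equation}

Take the first function, and let $f$ be a cusp form of weight $2$ for $\Gamma$. Multiply \eqref{E.poisson} by $f(z)\im z$, integrate over $\Gamma\backslash\Hh$, and unfold. Note that $f(z)\xi^2\im z$ is holomorphic in $z$. If $\det x>0$, then $G_t=e^{-2\pi t\det x\cosh\rho}$, where $\rho$ is the distance from $z$ to $xw$. By the mean value property, the orbit of $x$ contributes $-\im w\,e^{-2\pi t\det x}(f|_2x)(w)$. If $\det x<0$, then $G_t$ is radial about $x\bar w$, where $\xi$ vanishes, and the contribution is $0$. If $x$ has rank one, we may assume $c=d=0$ after a change of cusp. Then $G_t\xi^2\im z$ depends only on $\im z$, and the contribution is $0$ by cuspidality. Thus the correspondence $Q\mapsto Z$ kills the holomorphic differentials, and is zero in $\mathrm{End}(J)\otimes\R$.

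Now take the second function. For $x\ne0$ put
$$F_t(x)=e^{-2\pi t\det x}\int_{4\pi t|\eta|^2}^\infty e^{-u}\frac{du}u,\qquad\text{so that}\qquad 0\leqslant F_t(x)\leqslant G_t\log\Bigl(1+\frac1{4\pi t|\eta|^2}\Bigr).$$
For the hyperbolic metric, where $\eta\neq0$, we have $\Delta\log|\eta|^2=1$ and $\bigl|\nabla\log|\eta|^2\bigr|=|\xi/\eta|$. Hence $\Delta F_t(x)=\phi_t(x)$, with an additional mass $-4\pi e^{-2\pi t\det x}$ at $xw$ if $\det x>0$. Sum the $F_t(x)$ over $x\ne0$ as in \eqref{E.poisson}. Since $\phi_t(0)=-1$, we obtain a locally integrable function $F\geqslant0$ on $\Gamma\backslash\Hh$ with
$$\Delta F=1+Y^2/I-4\pi\delta_Z .$$
Let $\chi$ equal $1$ outside the cusp regions $\im z\geqslant1$, and decrease linearly in each of them from $1$ at height $1$ to $0$ at height $T$, vanishing beyond. Positivity of $F$ gives $\liminf_{T\to\infty}\int F\Delta\chi\geqslant0$. Therefore $4\pi\deg Z\leqslant(1+Y^2/I)\pi\mu/3$.
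\end{prf}

\subsection{The Winding Relation}\label{SS.wind}
Let $E/K$ represent a non-trivial point of $X_A$, and put $N=12I$. Extend the basis of $E[n]$ to a basis $\alpha$ of $E[N]$. We may assume that $P=(E,\alpha)$ lies on $X$.

For $m\geqslant1$, let $T_m$ be the correspondence on $\Xx$ sending $(E_0,\alpha_0)$ to the sum of the $(E',\alpha')$, taken over the classes of triples $(E',\alpha',\phi)$ where $\phi\colon E_0\to E'$ has degree $m$ and ${\alpha'}^{-1}\phi\alpha_0\in A/NM$. It is defined over $\Q$, and $T_m(P^\sigma)$ depends only on $\sigma|_K$.

For each embedding $\sigma$ of $K$ choose a point $Q_\sigma=(E^\sigma,\sigma\alpha u)$ on $X$, where $u\in\GL(\Z/N\Z)$. Let $L_\sigma\subset M$ be the preimage of $(A/NM)u$. It is a left $A$-module of index $I$, and the part of $T_m(P^\sigma)$ on $X$ is the sum of the $xQ_\sigma$ with $x\in\Gamma\backslash L_\sigma$ of determinant $m$. As $\bar A=A$, we have $Ax\subset L_\sigma^*$ for $x\in L_\sigma^*$. Comparing covolumes gives
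\begin{equation}\label{E.det}
\det x\geqslant1/I\qquad\bigl(x\in(L_\sigma^*)^+\bigr).
\end{equation}
Let $Z_\sigma$ be the divisor $Z$ attached to $L_\sigma$ and $Q_\sigma$, and put
$$W_\sigma=\sum_{x\in\Gamma\backslash L_\sigma^+}\frac{e^{-2\pi\det x/Y}}{\det x}\,xQ_\sigma,\qquad
W_\sigma^*=\frac1I\sum_{x\in\Gamma\backslash(L_\sigma^*)^+}\frac{e^{-2\pi Y\det x}}{\det x}\,xQ_\sigma .$$

\begin{prop}\label{P.wind}
We have $\sum_\sigma[W_\sigma]=\sum_\sigma[W_\sigma^*]$.
\end{prop}
\begin{prf}
Let $\mathcal J$ be the Jacobian of $\Xx$. By Proposition~\ref{P.theta}, applied to each pair of components, the element $\Theta(t)=\sum e^{-2\pi mt}T_m$ of $\mathrm{End}(\mathcal J)\otimes\R$ decays exponentially at $0$ and at $\infty$. Hence $\sum T_mm^{-s}$ is entire, and its value at $1$ is $\Omega=2\pi\int_0^\infty\Theta(t)\,dt$.

We claim that $\Omega$ kills $\mathcal J(\Q)\otimes\R$. Up to isogeny over $\Q$, the variety $\mathcal J$ is a product of Hecke-stable factors, each a power of the abelian variety of a newform $f$ of weight $2$. If $L(f,1)\ne0$, the factor has finitely many rational points by Kato's theorem \cite[Corollary~14.3]{Ka04}. Otherwise $L(f',1)=0$ for all conjugates $f'$ of $f$, by Shimura \cite{Sh77}. The matrix coefficients of $\sum T_mm^{-s}$ on the representation attached to $f'$ are zeta integrals of the characteristic function of $A\otimes\hat\Z$. Hence they are entire multiples of $L(f',s)$, by \cite[Theorem~3.3]{GJ72}, and $\Omega$ vanishes on this factor. The claim follows.

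Applying it to the trace of $P$, and keeping the part on $X$, we obtain
$$\sum_\sigma2\pi\int_0^\infty[Z_{L_\sigma}(t)]\,dt=0 .$$
The range $t\geqslant1/Y$ contributes $[W_\sigma]$. By Proposition~\ref{P.theta}, the range $t\leqslant1/Y$ contributes $-[W_\sigma^*]$.
\end{prf}

The two relations can be compared because all multiples of a matrix define the same point. Inequalities between divisors are meant coefficientwise.

\begin{lemm}\label{L.dom}
For $1\leqslant y\leqslant Y$, the part of $W_\sigma$ with $\det x\geqslant y$ is $\ll(yY)^{-1/2}Z_\sigma$. If $Y=\sqrt I$, then $W_\sigma^*\ll Y^{-1/2}Z_{L_\sigma^*}(Y)$.
\end{lemm}
\begin{prf}
For $m>0$ and $0<U\leqslant T$ we have
$$\sum_{k\geqslant1,\ k^2m\geqslant U}\frac{e^{-2\pi k^2m/T}}{k^2m}\ll(UT)^{-1/2}\sum_{k\geqslant1}e^{-2\pi k^2m/T}.$$
Indeed, for $m>T$ this holds termwise, and for $m\leqslant T$ the left side is $O((mU)^{-1/2})$ while the last sum is $\gg\sqrt{T/m}$. Apply this to the multiples of each primitive vector, with $(U,T)=(y,Y)$ for the first statement and, using \eqref{E.det}, with $(U,T)=(1/I,1/Y)$ for the second.
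\end{prf}

\section{The Isogenous Conjugates}\label{S.isog}
When $E^\sigma$ is isogenous to $E$, the point $P$ may occur in $Z_\sigma$ with large multiplicity, and Lemma~\ref{L.dom} is not enough. To compensate, we use sums of matrices as well as multiples.

Keep the setting of Subsection~\ref{SS.wind}, and drop the index $\sigma$. Assume that $E_Q$ is isogenous to $E_P$. Since there is no complex multiplication, the homomorphisms $E_Q\to E_P$ with matrix in $L$ form a cyclic group $\Z x_1$. Put $\nu=\det x_1$. Let $\mathcal B(y)$ be the set of $x\in\Gamma\backslash L^+$ with $\det x\leqslant y$ and $xQ\ne P$, and put
$$S_v(y)=\sum_{x\in\mathcal B(y)}\gamma_v(xQ),\qquad S(y)=\sum_vn_vS_v(y),\qquad\theta=\frac{\sqrt{y(y+\nu)}}Y .$$

\begin{prop}\label{P.isog}
There is a constant $C$ such that, for $1\leqslant y,\nu\leqslant Y\leqslant N$,
$$S(y)\ll\theta\log(2y)\,S(CY)+y^2\log N .$$
\end{prop}

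\begin{lemm}\label{L.lattice}
Let $\Lambda$ be a Euclidean lattice of rank at most $4$, containing two independent vectors of squared lengths $O(y)$ and $O(\nu)$. Then the number of its vectors of squared length $O(y)$ is $O(\theta)$ times the number of those of squared length at most $Y$.
\end{lemm}
\begin{prf}
The number of vectors of squared length at most $u$ has order $\prod_i\max\{1,\sqrt{u/m_i}\}$, where the $m_i$ are the squared successive minima. Here $m_1\ll y$ and $m_2\ll y+\nu$.
\end{prf}

\begin{prf}[of Proposition~\ref{P.isog}]
It suffices to prove that $S_v(y)\ll\theta\log(2y)S_v(CY)+R_v$. Here $R_v=y^2\log N$ for infinite $v$, and
$$R_v=-\sum_{m\leqslant y}\sigma_1(m)\log|m\nu N|_v$$
for finite $v$, with $\sigma_1$ the sum of divisors. We may change the bases of $P$ and $Q$, at the cost of replacing $L$ by another lattice of index $I$. We go through the three kinds of discs.

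\smallskip
\emph{Case} (c). Let $v\mid p$. Split $\mathcal B(y)$ into $O(\log2y)$ classes according to $|\det x|_v$. Fix a class, on which this value is $|m|_v$, and put $s_0=-4\log|m\nu N|_v$. For $s>s_0$, let $\Lambda_s$ be the group of homomorphisms $E_Q\to E_P$ defined modulo the ideal $\mathfrak a=\{a:|a|_v\leqslant|N|_v^2e^{-s}\}$, whose matrix on the $N$-torsion lies in $L/NM$. The matrix makes sense by the remark defining the disc. With the degree form, $\Lambda_s$ is a Euclidean lattice of rank at most $4$, and it contains $x_1$.

Let $\phi\in\Lambda_s$ satisfy $|\deg\phi|_v\geqslant|2m|_v$. We claim that there is exactly one point $P'\in D_v$ with $\gamma_v(P')>s_0/2$ such that $\phi$ lifts to an isogeny $E_Q\to E_{P'}$. Moreover $\gamma_v(P')\geqslant s-s_0$, and $P'=P$ if and only if $\phi\in\Q x_1$.

If $p\nmid m\nu N$, this holds because kernels of order prime to $p$ lift uniquely. Otherwise the deformations in question are trivial modulo $p^2$. By the theory of Serre--Tate and Grothendieck--Messing \cite{Me72}, they correspond to liftings of the Hodge line in $H^1_{\mathrm{dR}}(E_P)$, and $\phi$ lifts exactly when $\phi^*$ maps this line into the Hodge line of $E_Q$. There is one such line, and it depends only on $\Q\phi$. As $\det\phi^*$ generates the ideal $(\deg\phi)$, this line is congruent to the Hodge line of $E_P$ modulo $\mathfrak a/(2m)$. The claim follows.

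Consequently, the elements $x$ of our class with $\gamma_v(xQ)\geqslant s$ reduce to distinct elements of $\Lambda_s\setminus\Q x_1$. Suppose that there is such an $x$. For every $\phi\in\Lambda_s$, one of the elements $\phi+kx$, $0\leqslant k\leqslant5$, lies outside $\Q x_1$ and has $|\deg|_v\geqslant|2m|_v$. Indeed, at most one of them lies in $\Q x_1$, and the second difference of their degrees is $2\deg x$. The claim and Lemma~\ref{L.lattice} now give
$$\#\{x\text{ in the class}:\gamma_v(xQ)\geqslant s\}\ll\theta\,\#\{x\in\mathcal B(CY):\gamma_v(xQ)\geqslant s-s_0\}.$$
Integrate this over $s>s_0$ and sum over the classes. The ranges $s\leqslant s_0$ contribute $O(R_v)$ in total, because the points with determinant $m$ lie in $O(\sigma_1(m))$ fibres, each of which meets $D_v$ in at most $576$ points.

\smallskip
\emph{Case} (b). Assume that $P$ and $Q$ reduce to the cusp $\infty$, and put $l_P=-\log|q(P)|_v$ and $l_Q=-\log|q(Q)|_v$. The points $xQ$ in $D_v$ come from $x=\pm\smat ab0d$ with $a,d>0$, and $t(xQ)^d=\zeta_N^bt(Q)^a$. The set $\Pi$ of diagonals $(a,d)$ which occur in $L$ is stable under multiplication by positive integers. For each diagonal, $b$ runs through one class modulo a fixed divisor $b_0$ of $I$. This gives $dN/b_0\geqslant12$ points. Put
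$$\Phi(a,d)=b_0^{-1}\min\{dl_P,al_Q\}.$$
At each of these points $\gamma_v\geqslant\min\{l_P,al_Q/d\}/N$, with equality unless $|t(xQ)|_v=|t(P)|_v$. In the latter case the isogeny $x_1$ shows that $t(xQ)/t(P)$ is a root of unity of order dividing $d\nu N$. Hence the contribution of $(a,d)$ to $S_v$ is $\gg\Phi(a,d)$ and $\ll\Phi(a,d)-\log|d\nu N|_v$. Since $\Phi$ is homogeneous of degree $1$, summation along rays gives
\begin{equation}\label{E.rays}
\sum_{(a,d)\in\Pi,\ ad\leqslant y}\Phi(a,d)\ll\frac yY\sum_{(a,d)\in\Pi,\ ad\leqslant Y}\Phi(a,d).
\end{equation}
As $y/Y\leqslant\theta$, this settles the case.

\smallskip
\emph{Case} (a). Let $P=\Gamma z$ and $Q=\Gamma w$, with $z,w$ in the fundamental domain. Then $S_v(y)$ is the sum of $k(xw)$ over the $x\in L^+$ with $\det x\leqslant y$, $\im xw>1/2$ and $xw\notin z+N\Z$. Put $\ell(x)=\log^+(4|xw-z|)^{-1}$, so that
$$\ell(x)\leqslant k(xw)\leqslant\ell(x)+\log(1+8u).$$

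The upper triangular matrices with diagonal $(a,d)$ give a progression of step $b_0/d$. For it, the upper bound in \eqref{E.prog} is
$$\Phi(a,d)=2\pi b_0^{-1}\max\bigl\{0,\min\{d\im z,a\im w\}-d/2\bigr\}.$$
So the contribution of $(a,d)$ is $O(\Phi(a,d)+\log N)$ plus the sum of its $\ell(x)$. It is also at least $\Phi(a,d)/3-O(1)$, because the terms at $z+Nb$ with $b\ne0$ account for at most $\Phi(a,d)/12$. Estimate \eqref{E.rays} applies again.

Group the matrices with $c\ne0$ into classes modulo integer translations of $xw$. For them $\im xw\leqslant2y$. The number of classes with $\im xw\geqslant u$ is $O(y^2/u)$, since there are $O(y/u)$ bottom rows and at most $y$ classes for each. By \eqref{E.prog} they contribute $O(y^2\log2y)$ plus the sum of their $\ell(x)$.

It remains to bound $\sum\ell(x)$, which has $O(y^2)$ non-zero terms. Put
$$U(x)=(cw+d)\sqrt{\im z/\im w},\qquad V(x)=\bigl(aw+b-(cw+d)z\bigr)\sqrt{\im z/\im w},$$
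and $\|x\|^2=|U|^2+|V|^2$. Then $xw-z=V/U$ and $\det x=|U|^2\im xw/\im z$. For non-zero $x\in M$ we have $\|x\|^2\geqslant\im z/\im w\geqslant1/\nu$. Let $s_0$ be a large constant multiple of $\log N$. For $s>s_0$, let $\Lambda_s\subset L$ be generated by $x_1$ and by the $x$ in our sum with $\ell(x)\geqslant s$.

These generators satisfy $\|x\|^2\ll\det x$ and $|V(x)|\ll Ne^{-s}$. By Cramer's rule, every $\phi\in\Lambda_s$ with $\|\phi\|^2\ll Y$ has $|V(\phi)|\leqslant N^{O(1)}e^{-s}$. If $\phi\notin\Q x_1$, it follows that $\phi\in\mathcal B(CY)$ and $\ell(\phi)\geqslant s-s_0$. We apply Lemma~\ref{L.lattice} and integrate over $s$ as in case (c), obtaining $\sum\ell(x)\ll\theta S_v(CY)+y^2\log N$.
\end{prf}

\section{The Non-Reflexive Points}\label{S.proof}
\subsection{Proof of Theorem~\ref{T.main}}
Keep the setting of Subsection~\ref{SS.wind}. Let $\nu_\sigma$ be the number $\nu$ of Section~\ref{S.isog}, with $\nu_\sigma=\infty$ if $E^\sigma$ is not isogenous to $E$. For the identity embedding $\nu_\sigma=1$. A prime on a divisor means that the point $P$ is removed.

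Take $Y=\sqrt I$. If $x\in(L_\sigma^*)^+$ satisfies $xQ_\sigma=P$, then $nx$ defines an isogeny $\psi$ satisfying the trace condition in \eqref{E.refl}. As our point is not reflexive, $\det x\geqslant1/Y$. Therefore
\begin{equation}\label{E.mult}
\text{the multiplicity of $P$ in $(Y^2/I)Z_{L_\sigma^*}(Y)$ is $O(1)$.}
\end{equation}
The multiplicity $r_\sigma$ of $P$ in $Z_\sigma$ is then $O(1+\sqrt{Y/\nu_\sigma})$.

An isogeny of degree $m$ changes $h(j)$ by at most $10+12\log m$, see \cite{Pz19}. Using the degree bound of Proposition~\ref{P.theta} with $2Y$ and $Y/2$ to absorb the logarithms, we get $h(Z_\sigma)\ll\mu H$. Since $\gen{P,Z_\sigma}=0$, we have $-\gen{P,Z'_\sigma}=r_\sigma\gen{P,P}$. Now \eqref{E.neron}, \eqref{E.tilde} and Proposition~\ref{P.height} give
\begin{equation}\label{E.Z}
S_\sigma(CY)\ll\tilde g(Z_\sigma')\ll\bigl(1+\sqrt{Y/\nu_\sigma}\bigr)H .
\end{equation}
The same results, with Lemma~\ref{L.dom} and \eqref{E.mult}, give
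\begin{equation}\label{E.dual}
\gen{P,W_\sigma^*}\leqslant O(Y^{-1/2}H).
\end{equation}

Let $B$ be a parameter with $1\leqslant B\leqslant\sqrt Y$. By Lemma~\ref{L.dom} with $y=1$ and by \eqref{E.Z},
$$\tilde g(W_\sigma')\ll Y^{-1/2}H\quad\text{if }\nu_\sigma=\infty,\qquad \tilde g(W_\sigma')\ll H/B\quad\text{if }\nu_\sigma>B^2 .$$
Suppose that $\nu=\nu_\sigma\leqslant B^2$, and put $y_0=B^2/\nu$. The terms of $W'_\sigma$ with $\det x>y_0$ contribute $O(H/B)$, again by Lemma~\ref{L.dom} and \eqref{E.Z}. In the remaining terms we replace $\tilde g$ by $\gamma$. By Proposition~\ref{P.disc} the error is $O(\sum_{m\leqslant y_0}m^{-1}\sigma_1(m)\log N)=O(y_0\log N)$. Summing Proposition~\ref{P.isog} over dyadic ranges, we bound these terms by
$$O\Bigl(\frac{\sqrt\nu+\sqrt{y_0}}Y\,S_\sigma(CY)+y_0\log N\Bigr).$$
Together with \eqref{E.Z} this gives
$$\tilde g(W_\sigma')\ll\frac HB+\frac1{\nu_\sigma}\Bigl(\frac{BH}{\sqrt Y}+B^2\log N\Bigr).$$
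On the other hand, for these $\sigma$ the multiplicity of $P$ in $W_\sigma$ is $\gg1/\nu_\sigma$.

Pair Proposition~\ref{P.wind} with $[P]$, and use \eqref{E.dual} and $\gen{P,W_\sigma'}\geqslant-\tilde g(W_\sigma')$. Dividing by $\sum_{\nu_\sigma\leqslant B^2}1/\nu_\sigma$, which is at least $1$, we obtain
$$\gen{P,P}\ll\Bigl(\frac{d+B}{\sqrt Y}+\frac\iota B\Bigr)H+B^2\log N .$$
Choose $B$ to be a large constant multiple of $\iota$. If the constant $c$ in the hypothesis $d\leqslant c\sqrt Y$ is small enough, then $B\leqslant\sqrt Y$ and $\gen{P,P}\leqslant H/26+O(\iota^2\log N)$. Proposition~\ref{P.height} completes the proof.\hfill$\square$

\subsection{Proof of Theorem~\ref{T.points}}
We use the following known estimates for an elliptic curve $E$ over a field $K$ of degree $d$, with $h=h(j(E))$.
\begin{itemize}\addtolength{\itemsep}{-0.4\baselineskip}
\item We have $\#E(K)_{\mathrm{tors}}\ll d(h+\log2d)$ \cite{Da97,GR25}. If $j(E)$ is an algebraic integer, then $\#E(K)_{\mathrm{tors}}\ll d\log2d$ \cite{HS99}.
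\item If $E$ has no CM, a cyclic $K$-isogeny from $E$ has degree $O(d^2(h+\log2d)^2)$ \cite{GR14}.
\item If $E$ has no CM, its Galois image has index at most $(2d(1+h))^{O(1)}$ in $\GL(\hat\Z)$ \cite{Lo15}.
\end{itemize}

For the first item, note that the Galois image modulo $I$ lies in $A/IM$, which has $I^3$ elements. Its index is therefore $\gg\sqrt I$. Theorem~\ref{T.main} gives $I\leqslant(2d\log2I)^{O(1)}$, as required.

The bound in the third item follows from Theorem~\ref{T.main} and the second estimate. For $X_0(n)$, condition \eqref{E.refl} says that
\begin{equation}\label{E.borel}
\psi\sigma=\smat0b00\ \text{ on }E[n],\qquad\deg\psi<n^{3/2}.
\end{equation}
If $\iota=1$, then $\psi$ is a non-zero integer divisible by $n$, which is impossible. Now let $n$ be prime. The $\sigma$ with $E^\sigma$ isogenous to $E$ form a group containing $\mathrm{Gal}(\bar\Q/K)$. The parity of the $n$-adic order of the degree of an isogeny defines a character of this group, trivial on $\mathrm{Gal}(\bar\Q/K)$. Under \eqref{E.borel} the prime $n$ divides $\deg\psi$ exactly once, so the character is non-trivial and $d$ is even.

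For the second item, let $e_1\in E(K)$ have order $n$; we must show that $n\ll d^4$. If $E$ has CM, this follows from the first estimate. If $(E,\gen{e_1})$ is non-trivial and not reflexive, then either $n\ll d^4$, or Theorem~\ref{T.main} and the first estimate give $n\ll d^3\log n$, which is enough.

Suppose finally that \eqref{E.borel} holds, and put $n'=n/\gcd(b,n)$. The kernel of $\psi$ has at least $n\gcd(b,n)$ elements, so $n'>\sqrt n$. The isogeny $\psi$ maps $E^\sigma[n]/\gen{\sigma e_1}\cong\mu_n$ onto the subgroup of order $n'$ of $\gen{e_1}$. It is defined over an extension of $KK^\sigma$ of degree at most $2$, and this extension therefore contains $\zeta_{n'}$. The field $F=K\cap\Q(\zeta_{n'})$ is also contained in $K^\sigma$, whence
$$\varphi(n')=[F:\Q]\,[K(\zeta_{n'}):K]\leqslant2[F:\Q]\,[K^\sigma:F]=2d .$$
Thus $n<n'^2\ll d^3$.\hfill$\square$

\section{The Reflexive Points}\label{S.refl}
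For a reflexive point the two sides of Proposition~\ref{P.wind} may cancel. The positive relation still transfers the problem to the single curve $X^0$.

Write $\mathrm{rd}$ for the root discriminant. Let $V(d)\in[0,\infty]$ be minimal such that
$$h(P_0)\leqslant13\log\mathrm{rd}\,\Q(P_0)+V(d)$$
for all non-cuspidal $P_0\in X^0(\bar\Q)$ with $[\Q(j(P_0)):\Q]\leqslant d$. The canonical class of $X^0$ has degree $48=576/12$. So the inequality announced in \cite[Theorem~A]{OAI26} would give a finite, effective bound for $V(d)$.

\begin{prop}\label{P.refl}
There is a constant $c>0$ such that every non-trivial point of $X_A$ of degree $d\leqslant cI^{1/6}$, reflexive or not, has height $O(d\log I+V(d))$.
\end{prop}
\begin{prf}
Take $Y=I^{1/3}$. Then \eqref{E.mult} follows from \eqref{E.det} alone, so \eqref{E.Z} holds. Proposition~\ref{P.isog} for $\nu_\sigma\leqslant Y$, and Lemma~\ref{L.dom} otherwise, give $S_\sigma(1)\ll Y^{-1/2}H+\log N$.

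Every conjugate $P'\ne P$ of $P$ over $\Q(\zeta_N)$ occurs in some $T_1(P^\sigma)$. For finite $v\nmid N$, the sum $\sum_{P'}\gamma_v(P')$ is a sum of intersection multiplicities on a smooth model, and so bounds the contribution of $v$ to the different of $\Q(P)$. The subfield $\Q(\pi P)$ has degree $O(d)$, so the primes dividing $N$ contribute $O(\log2d\,\log N)$ to the logarithm of its root discriminant. Hence
$$\log\mathrm{rd}\,\Q(\pi P)\ll d\bigl(I^{-1/6}H+\log N\bigr),$$
and the definition of $V(d)$ gives the result.
\end{prf}

By Dickson's classification, a subgroup of $\GL(\mathbb F_p)$ not containing $\SL(\mathbb F_p)$ has a subgroup of index at most $60$ inside a Borel or a Cartan subgroup. Thus Proposition~\ref{P.refl} applies to every modular curve of exact prime level $p$, and to all curves above it, in degrees up to a constant multiple of $p^{1/6}$. A polynomial bound for $V(d)$ would remove the reflexive points from the first item of Theorem~\ref{T.points}. We do not prove such a bound.

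\end{document}
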